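\documentclass[english]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Stability of Multi-kinks]{Stability of Multi-kinks for Wave Equations on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that multi-kinks with arbitrary distinct velocities are orbitally stable in the energy space for the scalar field equation
\[
\partial_{tt}\phi-\partial_{xx}\phi+W'(\phi)=0 .
\]
No spectral assumption is made and the nonlinearity may be quadratic at the vacua, so the $\phi^4$ and $\phi^6$ models are included. If the kinks have neither internal modes nor threshold resonances, as in the $\phi^6$ model, we also prove asymptotic stability. The main tool is a monotonicity formula, valid for all finite energy solutions, in which the line across which momentum is measured is selected at each time by a maximization. As a further application, the energy of every solution has a limiting distribution in velocity.
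\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns solitons that move apart under the wave equation
\begin{equation}\label{eq:main}
\partial_{tt}\phi-\partial_{xx}\phi+W'(\phi)=0,\qquad (t,x)\in\R\times\R .
\end{equation}
We assume throughout that
\begin{equation}\label{eq:W}
W\in C^\infty(\R),\quad W\ge0,\quad W''>0\ \text{on}\ \{W=0\},\quad \int_0^{\infty}\sqrt W=\int_{-\infty}^0\sqrt W=\infty .
\end{equation}
The zeros of $W$ are called vacua. Standard examples are the $\phi^4$ model $W=\frac14(1-\phi^2)^2$, the $\phi^6$ model $W=\frac12\phi^2(1-\phi^2)^2$, and the sine-Gordon model $W=1-\cos\phi$. Two adjacent vacua are joined by static solutions, the kinks. We show that any sum of kinks receding from each other is stable for all positive times.

\subsection{Historical background}

Linearizing a dispersive equation around a sum of solitons produces a charge transfer Hamiltonian, that is, an operator with several potentials traveling at different velocities. Rodnianski--Schlag--Soffer \cite{RSS,RSS2} proved dispersive estimates for such Schr\"odinger operators and deduced the asymptotic stability of multi-solitons; see also Perelman \cite{Per}. Chen \cite{GC} developed the linear theory for the wave equation in $\R^3$, with the stability of multi-solitons as its goal, and applied it in \cite{GC4}. Chen--Jendrej \cite{CJ2} proved conditional asymptotic stability of multi-solitons for Klein--Gordon equations in $\R^3$. For one-dimensional Schr\"odinger models see Chen--Moutinho \cite{CM}.

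In these works even the boundedness of the perturbation is obtained from dispersion. That route is closed for \eqref{eq:main} in the energy space. The nonlinearity is in general quadratic or cubic, linear waves decay no faster than $t^{-1/2}$, and small solutions need not decay at all, as the sine-Gordon breathers show.

A second route uses localized conservation laws. It was introduced by Martel--Merle--Tsai for the generalized KdV equation \cite{MMT1}. For Schr\"odinger equations \cite{MMT2} it requires, among other things, a flatness condition on the nonlinearity at zero. For \eqref{eq:main} it leaves an error of size $t^{-1}\|\vec u\|^3$, where $\vec u$ is the perturbation. This is not integrable in time.

Single kinks are much better understood. Their orbital stability goes back to Henry--Perez--Wreszinski \cite{HPW}. Asymptotic stability was proved in weighted spaces for certain flat potentials by Kopylova--Komech \cite{KK}, for odd perturbations of the $\phi^4$ kink by Kowalczyk--Martel--Mu\~noz \cite{KMM1}, and in the energy space under a repulsivity condition by Kowalczyk--Martel--Mu\~noz--Van Den Bosch \cite{KMMV}.

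For several kinks with distinct velocities, Chen--Jendrej \cite{CJ1} constructed solutions that converge to a given multi-kink. Slowly moving pairs were studied by Jendrej--Kowalczyk--Lawrie \cite{JKL} and Moutinho \cite{Mou}. For the sine-Gordon equation, integrability yields stability results \cite{MP,CLL}. To our knowledge, no stability theorem for all times was available for multi-kinks of a non-integrable model with velocities that are not small.

\subsection{Multi-kinks and main results}

We write $\vec\phi=(\phi,\partial_t\phi)$, $\HH=H^1(\R)\times L^2(\R)$ and $\gamma_v=(1-v^2)^{-1/2}$. The densities of energy, momentum and stress are
\[
e=\tfrac12(\phi_t^2+\phi_x^2)+W(\phi),\qquad p=-\phi_t\phi_x,\qquad q=\tfrac12(\phi_t^2+\phi_x^2)-W(\phi).
\]

\begin{defn}\label{def:conf}
A \emph{configuration} consists of vacua $\omega_0,\dots,\omega_N$, with $\omega_{j-1}$ and $\omega_j$ distinct and adjacent, and of velocities
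\[
-1<v_1<\dots<v_N<1 .
\]
Let $H_j$ be a solution of $H_j''=W'(H_j)$ with $H_j(-\infty)=\omega_{j-1}$ and $H_j(+\infty)=\omega_j$. It may be a kink or an antikink. Put $M_j=\int (H_j')^2$, $\gamma_j=\gamma_{v_j}$ and
\[
\vec H_{j,v}(x)=\big(H_j(\gamma_vx),\,-v\gamma_vH_j'(\gamma_vx)\big).
\]
The \emph{multi-kink} with positions $\mathbf x=(x_1,\dots,x_N)$ is
\[
\vec S(\mathbf x)=(\omega_0,0)+\sum_{j=1}^N\big(\vec H_{j,v_j}(\cdot-x_j)-(\omega_{j-1},0)\big).
\]
\end{defn}

Our first result holds for every configuration of every model.

\begin{thm}[Orbital stability]\label{thm:orb}
Fix a configuration. There are positive constants $C,\theta,\epsilon_0,L_0$ with the following property. Let $0\le\epsilon\le\epsilon_0$ and $L\ge L_0$, and let $\phi$ solve \eqref{eq:main} with
\[
\|\vec\phi(0)-\vec S(\mathbf x^0)\|_{\HH}\le\epsilon,\qquad x^0_{j+1}-x^0_j\ge L\quad(1\le j<N).
\]
Then there is a $C^1$ path $\mathbf x(t)$ such that
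\[
|\mathbf x(0)-\mathbf x^0|+\sup_{t\ge0}\Big(\|\vec\phi(t)-\vec S(\mathbf x(t))\|_\HH+\max_j|\dot x_j(t)-v_j|\Big)\le C\big(\epsilon+e^{-\theta L}\big).
\]
Moreover, each $x_j(t)/t$ has a limit as $t\to\infty$.
\end{thm}

Together with the continuity of the flow on bounded time intervals, this shows that the solutions constructed in \cite{CJ1} are stable up to translations of the individual kinks.

The next result needs a spectral condition. It excludes internal modes and a resonance at the bottom of the continuous spectrum.

\begin{defn}\label{def:spec}
Let $H$ be a kink or antikink with limits $\omega_\pm$, and let $\mu_*=\min W''(\omega_\pm)$. We call $H$ \emph{regular} if, for $0<\mu\le\mu_*$, the equation $-f''+W''(H)f=\mu f$ has no nonzero bounded solution.
\end{defn}

\begin{thm}[Asymptotic stability]\label{thm:asym}
In Theorem \ref{thm:orb}, suppose that $H_j$ is regular for some $j$, and that $\epsilon_0$ is small and $L_0$ is large enough. Then there are a velocity $v_j^+$ with $|v_j^+-v_j|\le C(\epsilon+e^{-\theta L})$ and a $C^1$ function $\xi_j$ with $\xi_j-x_j$ bounded, such that $\dot\xi_j(t)\to v_j^+$ and
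\[
\lim_{t\to\infty}\big\|\vec\phi(t,\xi_j(t)+\cdot)-\vec H_{j,v_j^+}\big\|_{(H^1\times L^2)(-R,R)}=0\qquad\text{for every }R>0 .
\]
\end{thm}

\begin{rem}
Put $P=\big((W')^2/W-W''\big)(H)$. Then $H$ is regular if $P\ge\mu_*$ and $P\not\equiv\mu_*$. Indeed, let $f$ be a bounded solution as in Definition \ref{def:spec}. The function $g=f'-(H''/H')f$ is bounded and solves $g''=(P-\mu)g$. So $g^2$ is convex and bounded, and it follows that $g=0$. Then $f$ is a multiple of $H'$, and $f=0$ because $\mu\ne0$. This criterion contains the repulsivity condition of \cite{KMMV}. In the $\phi^6$ model $\mu_*=1$ and $P=1+3H^4$, so \emph{all multi-kinks of the $\phi^6$ model are asymptotically stable} in the sense of Theorem \ref{thm:asym}.
\end{rem}

The last result has no smallness assumption.

\begin{thm}[Asymptotic velocities]\label{thm:vel}
Let $\phi$ be any finite energy solution of \eqref{eq:main}. There is a positive measure $\mu_\infty$ on $[-1,1]$ such that, for all bounded continuous $f$,
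\[
\lim_{t\to\infty}\int f(x/t)\,e\,dx=\int f\,d\mu_\infty,\qquad
\lim_{t\to\infty}\int f(x/t)\,p\,dx=\int r f(r)\,d\mu_\infty(r).
\]
For every $\delta>0$ there is a finite set containing all limit points of $x_n/t_n$, for all sequences with $t_n\to\infty$ and $W(\phi(t_n,x_n))\ge\delta$.
\end{thm}

Thus every part of a solution that does not tend to a vacuum travels with a definite asymptotic velocity, as the soliton resolution conjecture predicts.

\begin{rem}
We do not describe the radiation, and we do not treat equal velocities. The $\phi^4$ kink has an internal mode and a resonance, so it is covered by Theorem \ref{thm:orb} but not by Theorem \ref{thm:asym}. Some condition is necessary in Theorem \ref{thm:asym}, because of the wobbling kinks of the sine-Gordon equation \cite{AMP}.
\end{rem}

\subsection{Main ideas}

Draw a line $x=yt$ between two neighboring kinks. We call it a \emph{cut}. The sum of the energies of the kinks, each measured in its own rest frame, controls the perturbation. Its time derivative is a negative multiple of the pressure $q-2yp+y^2e$ on the cut. Near a vacuum this pressure is a square, plus a total derivative, plus a cubic term of no definite sign. Averaging over $y$ leaves the error $t^{-1}\|\vec u\|^3$ mentioned above. It cannot be discarded, since a small lump of energy may stay between the kinks forever.

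We let the cut avoid such lumps. Consider the moment
\[
F(t,y)=\int|x-yt|\,e(t,x)\,dx .
\]
Its second derivative in $t$ is twice the pressure on the cut, and its second derivative in $y$ is $2t^2e(t,yt)$. Now set
\[
I(t)=\max_y\big\{F(t,y)-Kt(y-y_0)^2\big\}.
\]
At a maximum point the energy density is $O(K/t)$, whatever the solution is. The cubic term is then $O(t^{-3/2})$, which is integrable. The maximum point may jump, but a jump can only increase $I'$. So $I$ is convex up to an integrable error, and $I'$ serves as a monotone momentum. Section \ref{sec:cut} makes this rigorous.

Taking a maximum to gain convexity is reminiscent of Graf's construction in $N$-body scattering \cite{Gr}, and Theorem \ref{thm:vel} is a nonlinear counterpart of Derezi\'nski's asymptotic velocity \cite{De}. The Lyapunov functional follows the scheme of \cite{MMT1,MMT2}.

Once orbital stability is known, Theorem \ref{thm:asym} becomes a local statement near one kink. There we use the virial estimate of \cite{KMM2,KMMV}. Following an idea of Cuccagna--Maeda \cite{CuM}, we close it with a resolvent estimate instead of a second virial estimate.

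\subsection*{Notation}
We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$, and $\Box=\partial_{tt}-\partial_{xx}$. Integrals without limits are taken in $x$ over $\R$. We fix a smooth even convex function $h$ with $h(r)=|r|$ for $|r|\ge1$. Note that $h\geq0$ and $|h'|\le1$.

\subsection*{Organization}
Section \ref{sec:prelim} contains the conservation laws and a coercivity estimate. The monotonicity formula is proved in Section \ref{sec:cut}. Theorems \ref{thm:orb}, \ref{thm:vel} and \ref{thm:asym} are proved in Sections \ref{sec:orb}, \ref{sec:vel} and \ref{sec:asym}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conservation laws}

We use the standard Cauchy theory for \eqref{eq:main}; see \cite{KMMV,CJ1}. A finite energy solution is global, satisfies $\vec\phi-\vec\phi(0)\in C(\R;\HH)$, and tends to fixed vacua as $x\to\pm\infty$. The densities $e,p,q$ are continuous in $t$ with values in $L^1$, they satisfy $|p|,|q|\le e$, and
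\begin{equation}\label{eq:cons}
\partial_te+\partial_xp=0,\qquad\partial_tp+\partial_xq=0
\end{equation}
in the sense of distributions. In particular $E=\int e$ and $\int p$ are conserved.

Since $\int\sqrt{2W(\phi)}\,|\phi_x|\le E$, assumption \eqref{eq:W} confines the values of $\phi$ to a compact interval. Implicit constants may depend on this interval and on a bound for $E$. In Theorem \ref{thm:orb} both are determined by the configuration. On the interval we have $|W'|\lesssim\sqrt W$. Hence $|\partial_xW(\phi)|\lesssim e$, and
\begin{equation}\label{eq:point}
W(\phi(t,x))\lesssim\int_{x-1}^{x+1}e(t,x')\,dx' .
\end{equation}

For $y\in\R$, expanding the square gives
\begin{equation}\label{eq:press}
q-2yp+y^2e=(\phi_x+y\phi_t)^2+(1-y^2)\big(\tfrac12(\phi_t^2-\phi_x^2)-W(\phi)\big).
\end{equation}
Choose a smooth function $G$ that equals $\frac14(\cdot-\omega)^2$ near each vacuum $\omega$. Then
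\begin{equation}\label{eq:G}
|G(\phi)|+|\partial_tG(\phi)|\lesssim e .
\end{equation}
By \eqref{eq:main},
\begin{equation}\label{eq:lagr}
\tfrac12(\phi_t^2-\phi_x^2)-W(\phi)=\Box G(\phi)+\mathcal R,\qquad |\mathcal R|\lesssim\sqrt{W(\phi)}\;e .
\end{equation}
Indeed, $\mathcal R=(\frac12-G'')(\phi_t^2-\phi_x^2)+G'W'-W$. The factor $\frac12-G''$ vanishes near the vacua, and $G'W'-W$ vanishes there to third order.

\subsection{Coercivity near a multi-kink}

Fix a configuration and put
\[
U_j=(\gamma_j,\gamma_jv_j),\qquad Y_j=H_j'(\gamma_j(\cdot-x_j)).
\]
For a function $X=(X^0,X^1)$ of $x$, define
\[
\mathcal E_X=\int(X^0e-X^1p).
\]

\begin{lem}\label{lem:coer}
There are $c_1,C>0$ such that the following holds for large $\ell$. Suppose that $x_{j+1}-x_j\ge4\ell$. Put $B_j=\{|x-x_j|\le\ell\}$, and let $B_0$ be the complement of their union. Let $X$ be measurable, with values in the convex hull of the $U_j$, and with $X=U_j$ on $B_j$. Let $\vec\phi=\vec S(\mathbf x)+\vec u$, where $\vec u=(u_1,u_2)$ is small in $\HH$ and $\int u_1Y_j=0$ for all $j$. Then
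\begin{equation}\label{eq:coer}
c_1\|\vec u\|_\HH^2-Ce^{-c_1\ell}\le\mathcal E_X-\sum_jM_j\le C\|\vec u\|_\HH^2+Ce^{-c_1\ell},
\end{equation}
\begin{equation}\label{eq:locen}
\int_{B_0}e\lesssim\|\vec u\|_\HH^2+e^{-c_1\ell},\qquad\Big|\int_{B_j}e-\gamma_jM_j\Big|\lesssim\|\vec u\|_\HH+e^{-c_1\ell}.
\end{equation}
\end{lem}

\begin{proof}
Kinks converge to their limits exponentially. Up to errors $O(e^{-c_1\ell})$ we may therefore replace $\vec S$ by the $j$-th boosted kink on $B_j$, and by a vacuum on each component of $B_0$. This gives \eqref{eq:locen}. We have
\[
e-v_jp=\tfrac12(\phi_t+v_j\phi_x)^2+\tfrac12\gamma_j^{-2}\phi_x^2+W(\phi).
\]
So $\vec H_{j,v_j}$ is a critical point of $\gamma_j\int(e-v_jp)$, with critical value $M_j$. Taylor expansion yields
\[
\mathcal E_X=\sum_jM_j+Q(\vec u)+O\big(\|\vec u\|_\HH^3+e^{-c_1\ell}\big),
\]
where, with $S$ the first component of $\vec S$,
\[
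Q(\vec u)=\int\tfrac12X^0\big(u_2^2+u_{1,x}^2+W''(S)u_1^2\big)+X^1u_2u_{1,x}.
\]

It remains to bound $Q$ from below. Take smooth $\chi_0,\dots,\chi_N$ with $\sum\chi_j^2=1$ and $|\chi_j'|\lesssim\ell^{-1}$, such that for $j\ge1$ the function $\chi_j$ is supported in $B_j$ and equals $1$ for $|x-x_j|\le\ell/2$. Then
\[
Q(\vec u)=\sum_{j\ge0}Q(\chi_j\vec u)+O(\ell^{-2}\|\vec u\|_\HH^2).
\]
On the support of $\chi_0$, both $W''(S)$ and $X^0-|X^1|$ have positive lower bounds. So $Q(\chi_0\vec u)\gtrsim\|\chi_0\vec u\|_\HH^2$.

The operator $-\partial_x^2+W''(H_j)$ annihilates $H_j'$, which has no zeros, and its essential spectrum is positive. It is therefore coercive on the orthogonal complement of $H_j'$ in $H^1$. Since $|\int\chi_ju_1Y_j|\lesssim e^{-c_1\ell}\|\vec u\|_\HH$, the formula for $e-v_jp$ gives
\[
Q(\chi_j\vec u)\ge c\|\chi_j\vec u\|_\HH^2-Ce^{-c_1\ell}\|\vec u\|_\HH^2
\]
with $c>0$. We sum over $j$ and decrease $c_1$.
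\end{proof}

\section{Estimates along Moving Cuts}\label{sec:cut}

In this section $\phi$ is an arbitrary finite energy solution.

\subsection{A fixed cut}

Fix $a\in\R$, $|y_0|\le2$ and $L\ge64$. The constants below do not depend on these parameters. For $t\ge0$ and $|\eta|\le1$, put
\[
s=t+L,\qquad w=s^{1/3},\qquad y=y_0+\eta,\qquad\Gamma=a+y_0t+\eta s .
\]
For fixed $\eta$, the cut $x=\Gamma$ is a straight line with velocity $y$. We smooth $|x-\Gamma|$ at scale $w$, and we record the energy near the cut:
\[
\Phi=w\,h\Big(\frac{x-\Gamma}{w}\Big),\qquad m(t,\eta)=\int_{|x-\Gamma|\le2w}e\,dx .
\]
Define
\begin{equation}\label{eq:F}
F(t,\eta)=\int(\Phi-|x|)\,e+\int_0^t\!\!\int\sgn(x)\,p\,dx\,dt'-(1-y^2)\int\Phi_{xx}\,G(\phi).
\end{equation}
If $\int|x|e$ is finite, the first two terms add up to $\int\Phi e$ minus a constant. The form \eqref{eq:F} makes sense without this assumption.

\begin{lem}\label{lem:fixed}
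The function $F$ is $C^2$ in $t$ and $C^1$ in $\eta$, and
\begin{align}
\partial_tF&=\int\Phi_x(p-ye)+O(w^{-1}m),\label{eq:Ft}\\
\partial_\eta F&=-s\int\Phi_xe+O(sw^{-2}m),\label{eq:Feta}\\
\partial_{tt}F&\ge-C\big(w^{-1}m^{3/2}+w^{-2}m\big).\label{eq:Ftt}
\end{align}
\end{lem}

\begin{proof}
Let $D=\partial_t+y\partial_x$ and $r=(x-\Gamma)/w$. Then $D\Phi=\dot w\,(h(r)-rh'(r))$ and $\dot w=\frac13w^{-2}$. Hence $D\Phi$ and $b=\Phi_{xx}\ge0$ are supported in $|r|\le1$, and
\[
|D\Phi|\lesssim w^{-2},\qquad|D\Phi_x|+|D^2\Phi|\lesssim w^{-3},\qquad|\partial_{t,x}^kb|\lesssim w^{-1-k}\quad(k\le2).
\]
Let $F_0$ be the sum of the first two terms in \eqref{eq:F}. By \eqref{eq:cons},
\[
\partial_tF_0=\int(\Phi_te+\Phi_xp),\qquad\partial_{tt}F_0=\int(\Phi_{tt}e+2\Phi_{tx}p+\Phi_{xx}q).
\]
Since $\Phi_t=D\Phi-y\Phi_x$ and $\partial_\eta\Phi=-s\Phi_x$, the estimates \eqref{eq:Ft} and \eqref{eq:Feta} follow from \eqref{eq:G}.

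Next, $\Phi_{tx}=-yb+O(w^{-3})$ and $\Phi_{tt}=y^2b+O(w^{-3})$, with errors supported in $|r|\le1$. By \eqref{eq:press} and \eqref{eq:lagr},
\[
\partial_{tt}F_0=\int b\,(\phi_x+y\phi_t)^2+(1-y^2)\int b\,\big(\Box G(\phi)+\mathcal R\big)+O(w^{-3}m).
\]
The first term is nonnegative. By \eqref{eq:point} we have $W(\phi)\lesssim m$ on the support of $b$, so $\int b|\mathcal R|\lesssim w^{-1}m^{3/2}$. Finally,
\[
\int b\,\Box G(\phi)-\frac{d^2}{dt^2}\int b\,G(\phi)=-\int\big(2b_t\,\partial_tG(\phi)+(b_{tt}+b_{xx})G(\phi)\big)=O(w^{-2}m).
\]
This proves \eqref{eq:Ftt}. All time derivatives that occur are continuous, because $e,p,q$ and $\mathcal R$ are continuous in $t$ with values in $L^1$.
\end{proof}

\subsection{The optimal cut}

For $\Delta\in\R$ and $K>0$, set
\[
\Psi(t,\eta)=F(t,\eta)+s(\Delta\eta-K\eta^2),\qquad I(t)=\max_{|\eta|\le1}\Psi(t,\eta).
\]
For each $t$ choose any maximum point $\eta(t)$. No regularity of $\eta(t)$ is needed. Put
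\[
J(t)=(\partial_t\Psi)(t,\eta(t)).
\]

\begin{prop}[Monotonicity formula]\label{prop:mono}
There is $K_0$, depending only on $|\Delta|$, $E$, $W$ and the range of $\phi$, such that the following holds for $K\ge2K_0$. At $\eta=\eta(t)$,
\begin{gather}
|\eta|\le K_0/K,\qquad m\le C_Ks^{-2/3},\label{eq:low}\\
2K\eta=\Delta-\int\Phi_xe+O_K(s^{-1}),\label{eq:first}\\
J=\int\Phi_x(p-y_0e)+K\eta^2+O_K(s^{-1}).\label{eq:J}
\end{gather}
For $0<t_1<t_2$,
\begin{equation}\label{eq:mono}
J(t_2)\ge J(t_1)-C_K(t_1+L)^{-1/3}.
\end{equation}
Moreover, $I(t)/t$ converges as $t\to\infty$.
\end{prop}

\begin{proof}
By \eqref{eq:Feta}, $s^{-1}\partial_\eta\Psi=-2K\eta+O(E+|\Delta|)$. Hence $|\eta(t)|\le K_0/K\le\frac12$ for a suitable $K_0$.

Let $k=8w/s$. Since $s\ge64$, we have $k\le\frac12$. At the maximum point,
\[
\Psi(t,\eta+k)+\Psi(t,\eta-k)-2\Psi(t,\eta)\le0 .
\]
We evaluate this second difference term by term. Changing $\eta$ by $k$ moves the cut by $8w$. So the first term of \eqref{eq:F} contributes
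\[
w\int\big(h(r+8)+h(r-8)-2h(r)\big)\,e .
\]
The bracket is nonnegative by convexity, and it is at least $12$ for $|r|\le2$. This contribution is therefore at least $12wm$. The second term of \eqref{eq:F} does not depend on $\eta$. The third is $O(E/w)$ for every $\eta$. The remaining part of $\Psi$ contributes $-2Ksk^2=-128K/w$. Thus
\[
12wm\le(128K+CE)/w,
\]
which completes the proof of \eqref{eq:low}.

The maximum is interior, so $\partial_\eta\Psi=0$ there. With \eqref{eq:Feta} and \eqref{eq:low} this gives \eqref{eq:first}. By \eqref{eq:Ft},
\[
J=\int\Phi_x(p-y_0e)+\eta\Big(\Delta-\int\Phi_xe\Big)-K\eta^2+O_K(s^{-1}),
\]
and \eqref{eq:J} follows.

The term added to $F$ in $\Psi$ is affine in $t$. So \eqref{eq:Ftt} and \eqref{eq:low} give
\[
(\partial_{tt}\Psi)(t,\eta(t))\ge-C_*s^{-4/3},
\]
with $C_*$ depending on $K$. Put $\tilde I=I-\frac92C_*s^{2/3}$. This function is continuous. At each $t_0>0$ it is touched from below by the $C^2$ function
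\[
g(t)=\Psi(t,\eta(t_0))-\tfrac92C_*s^{2/3},
\]
and $g''(t_0)\ge0$.

It follows that $\tilde I$ is convex. Otherwise, for some small $\varepsilon>0$, the function $\tilde I+\varepsilon t^2$ minus an affine function would have an interior local maximum at some $t_0$. The same would hold with $g$ in place of $\tilde I$, giving $g''(t_0)+2\varepsilon\le0$.

The slope $g'(t_0)=J(t_0)-3C_*(t_0+L)^{-1/3}$ is then a subgradient of $\tilde I$ at $t_0$. So it is nondecreasing in $t_0$, which proves \eqref{eq:mono}. It is bounded by \eqref{eq:J}. Hence $\tilde I(t)/t$ converges, and so does $I(t)/t$.
\end{proof}

\section{Orbital Stability}\label{sec:orb}

We prove Theorem \ref{thm:orb}, except for its last assertion, which is proved in Section \ref{sec:vel}. We use an average of fixed cuts up to a large time and optimal cuts afterwards. The first stage serves only to make the final bound linear in $\epsilon$.

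\subsection{Bootstrap argument}

Define $\lambda_j$ and $y_j$, for $1\le j<N$, by
\begin{equation}\label{eq:jump}
U_{j+1}-U_j=2\lambda_j\,(y_j,1).
\end{equation}
If $v_j=\tanh\vartheta_j$, then $y_j=\tanh\frac12(\vartheta_j+\vartheta_{j+1})$. So $\lambda_j>0$ and $v_j<y_j<v_{j+1}$. Let $\nu\le\frac12$ be a positive lower bound for all the numbers $y_j-v_j$ and $v_{j+1}-y_j$. Put
\[
s=t+L,\qquad\ell=\nu s/4,\qquad\theta=c_1\nu/8,\qquad\delta=\epsilon+e^{-\theta L}.
\]
Then $e^{-c_1\ell}=e^{-2\theta s}\le\delta^2$.

As long as $\vec\phi(t)$ is close to a well separated multi-kink, the implicit function theorem gives a $C^1$ path $\mathbf x(t)$ such that
\[
\vec\phi(t)=\vec S(\mathbf x(t))+\vec u(t),\qquad\int u_1Y_j=0 .
\]
Initially, $\|\vec u(0)\|_\HH+|\mathbf x(0)-\mathbf x^0|\lesssim\epsilon$. We have $\partial_tu_1=u_2+\sum_k(\dot x_k-v_k)\gamma_kY_k$, and the matrix $(\int Y_jY_k)$ is almost diagonal. Differentiating the orthogonality conditions therefore gives
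\begin{equation}\label{eq:xdot}
|\dot x_j-v_j|\lesssim\|\vec u\|_\HH .
\end{equation}

Assume that on $[0,T]$ the decomposition holds, with
\begin{equation}\label{eq:boot}
\|\vec u(t)\|_\HH\le B\delta,\qquad x_{j+1}(t)-x_j(t)\ge L/2 .
\end{equation}
We will choose a small $\eta_0\le\nu/4$, then large $K$ and $B$, and finally $\epsilon_0$ and $L_0$. By \eqref{eq:xdot},
\[
|x_j(t)-x_j^0-v_jt|\lesssim B\delta(1+t).
\]
This improves the second inequality in \eqref{eq:boot}. We will improve the first to $\|\vec u\|_\HH\le C\delta$ with $C$ independent of $B$. A continuity argument and \eqref{eq:xdot} then finish the proof.

For $1\le j<N$ we apply Section \ref{sec:cut} with
\[
a=\tfrac12(x_j^0+x_{j+1}^0),\qquad y_0=y_j,\qquad\Delta=\Delta_j=\sum_{k>j}\gamma_kM_k-\sum_{k\le j}\gamma_kM_k ,
\]
and we mark the resulting objects by the index $j$. For $|\eta|\le\eta_0$, the window $|x-\Gamma_j|\le2w$ lies between $x_j(t)$ and $x_{j+1}(t)$, at distance at least $\nu s/2=2\ell$ from both. So the windows lie in $B_0$, and $x_{j+1}-x_j\ge4\ell$.

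Given $|\eta_j|\le\eta_0$, define
\begin{equation}\label{eq:X}
X=\tfrac12(U_1+U_N)+\tfrac12\sum_j(U_{j+1}-U_j)\,\partial_x\Phi_j .
\end{equation}
This function satisfies the hypotheses of Lemma \ref{lem:coer}, and so does any average of such functions. By \eqref{eq:jump},
\begin{equation}\label{eq:EX}
\mathcal E_X=\mathcal E_*-\sum_j\lambda_j\int\partial_x\Phi_j\,(p-y_je),
\end{equation}
where $\mathcal E_*=\mathcal E_{(U_1+U_N)/2}$ is conserved.

\subsection{Times up to $\delta^{-6}$}

Let $\mathfrak m=\int_{B_0}e$. By \eqref{eq:locen}, $\mathfrak m\lesssim\|\vec u\|_\HH^2+\delta^2$. Define
\[
\bar J_j=\frac1{2\eta_0}\int_{-\eta_0}^{\eta_0}\partial_tF_j\,d\eta,\qquad\bar{\mathcal L}=\mathcal E_*-\sum_j\lambda_j\bar J_j .
\]
Let $\bar X$ be the corresponding average of \eqref{eq:X}. The average of $\eta\,\partial_x\Phi_j$ is bounded by $\eta_0$. It vanishes outside the union of the windows, since $\partial_x\Phi_j$ is independent of $\eta$ there. So \eqref{eq:Ft} and \eqref{eq:EX} give
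\[
\bar{\mathcal L}=\mathcal E_{\bar X}+O\big((\eta_0+L^{-1/3})\mathfrak m\big).
\]
Fix $\eta_0$ so small that, by \eqref{eq:coer} and for large $L$,
\begin{equation}\label{eq:Lbar}
\tfrac12c_1\|\vec u\|_\HH^2-C\delta^2\le\bar{\mathcal L}-\sum_jM_j\le C\|\vec u\|_\HH^2+C\delta^2 .
\end{equation}

A given point $x$ belongs to the window only for $\eta$ in an interval of length $4w/s$. Hence $\int_{-\eta_0}^{\eta_0}m_j\,d\eta\le4w\mathfrak m/s$. Also $m_j\le\mathfrak m$. By \eqref{eq:Ftt} and $\lambda_j>0$,
\[
\frac{d\bar{\mathcal L}}{dt}\le C\,\frac{\mathfrak m}{s}\big(\mathfrak m^{1/2}+s^{-1/3}\big).
\]
Put $T_1=\delta^{-6}$. For $t\le\min(T,T_1)$ we obtain
\[
\bar{\mathcal L}(t)-\bar{\mathcal L}(0)\le CB^2\delta^2\big(B\delta\log(1+T_1)+L^{-1/3}\big)\le\delta^2,
\]
if $\epsilon_0$ is small and $L_0$ is large in terms of $B$. By \eqref{eq:Lbar},
\begin{equation}\label{eq:stage1}
\|\vec u(t)\|_\HH\le C_1\delta\qquad\text{for }0\le t\le\min(T,T_1),
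\end{equation}
with $C_1$ independent of $B$.

\subsection{Large times}

Suppose that $T>T_1$. Take $K\ge K_0/\eta_0$, so that the optimal cuts satisfy $|\eta_j(t)|\le\eta_0$. Define $X$ by \eqref{eq:X} with these cuts, and put
\[
\mathcal L=\mathcal E_*-\sum_j\lambda_jJ_j .
\]
For $t\ge T_1$ we have $s^{-1}\le\delta^6$. By \eqref{eq:J} and \eqref{eq:EX},
\[
\mathcal L=\mathcal E_X-K\s\sum_j\lambda_j\eta_j^2+O_K(\delta^6).
\]
By \eqref{eq:locen}, $|\Delta_j-\int\partial_x\Phi_j\,e|\lesssim\|\vec u\|_\HH+\delta$. So \eqref{eq:first} gives
\[
K\eta_j^2\le CK^{-1}\|\vec u\|_\HH^2+C_K\delta^2,
\]
with $C$ independent of $K$. We fix $K$ so large that the first term is absorbed by \eqref{eq:coer}. Then \eqref{eq:Lbar} holds with $\mathcal L$ in place of $\bar{\mathcal L}$.

By \eqref{eq:mono}, for $T_1\le t\le T$,
\[
\mathcal L(t)\le\mathcal L(T_1)+CT_1^{-1/3}=\mathcal L(T_1)+C\delta^2 .
\]
With \eqref{eq:stage1} we conclude that $\|\vec u(t)\|_\HH\le C_2\delta$, where $C_2$ does not depend on $B$. Choosing $B>2\max(C_1,C_2)$ closes the bootstrap. \qed

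\section{Asymptotic Velocities}\label{sec:vel}

\begin{proof}[Proof of Theorem \ref{thm:vel}]
Let $\mu_t$ be the image of the measure $e(t,x)\,dx$ under $x\mapsto x/t$. Since $|p|\le e$, the energy in $|x|\ge R+t$ is nonincreasing in $t$. So the family $(\mu_t)_{t\ge1}$ is tight, and its limit points as $t\to\infty$ are supported in $[-1,1]$.

Apply Proposition \ref{prop:mono} with $a=\Delta=0$, $L=64$ and any $|y_0|\le2$. By \eqref{eq:Feta} we have $|\partial_\eta F|\le CEs$. Hence
\[
0\le I(t)-F(t,0)\le CE^2s/K .
\]
The quotient $I(t)/t$ converges for every large $K$, and $F(t,0)$ does not depend on $K$. Therefore $F(t,0)/t$ converges. By \eqref{eq:F},
\[
\frac{F(t,0)}t=\int\big(|r-y_0|-|r|\big)\,d\mu_t(r)+\frac1t\int_0^t\!\!\int\sgn(x)\,p\,dx\,dt'+o(1).
\]
The case $y_0=0$ shows that the second term converges. So the first term converges for every $|y_0|\le2$. If $\mu$ is a limit point of $\mu_t$, the limit is $\int(|r-y_0|-|r|)\,d\mu$, whose second derivative in $y_0$ is $2\mu$. Hence there is only one limit point, which we call $\mu_\infty$.

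For $f\in C_c^\infty(\R)$ let $g(t)=\int f(x/t)e$. By \eqref{eq:cons},
\[
tg'(t)=\int f'(x/t)\Big(p-\frac xte\Big),\qquad|t(tg')'|\lesssim_fE .
\]
As a function of $\log t$, $g$ converges and has a bounded second derivative. So $tg'\to0$. The restriction of $f'$ to $[-2,2]$ is an arbitrary smooth function. By tightness and density, the statement about $p$ follows.

Finally, let $t_n\to\infty$ and $W(\phi(t_n,x_n))\ge\delta$. By \eqref{eq:point}, the interval $[x_n-1,x_n+1]$ carries energy at least $\delta/C$. So $x_n/t_n$ is bounded, and each of its limit points is an atom of $\mu_\infty$ of mass at least $\delta/C$. There are finitely many such atoms.
\end{proof}

We can now finish the proof of Theorem \ref{thm:orb}. There $\phi(t,x_j(t))$ stays close to $H_j(0)$, which is not a vacuum. So $x_j(t)/t$ has finitely many limit points. It is continuous and bounded for $t\ge1$, hence it converges.

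\begin{rem}
The convergence of the energy distribution also holds for fields $\phi:\R^{1+d}\to\R^n$ with $d=2,3$, if $W$ is smooth, $W(0)=0$, $W\gtrsim|\phi|^2$ and $|\nabla^2W|\lesssim1+|\phi|^2$. Fix a direction and integrate the densities over the hyperplanes orthogonal to it. Then \eqref{eq:cons}--\eqref{eq:lagr} are replaced by their integrated versions, with the full gradient in the Lagrangian, $G=\frac14|\phi|^2$ and $|\mathcal R|\lesssim|\phi|^3+|\phi|^4$. In place of \eqref{eq:point}, the Sobolev inequality on unit cubes gives $\int b|\mathcal R|\lesssim w^{-1}m^{3/2}$. Section \ref{sec:cut} and the proof above then show that every one-dimensional marginal of $\mu_t$ converges. By tightness and the Cram\'er--Wold theorem, $\mu_t$ converges.
\end{rem}

\section{Asymptotic Stability}\label{sec:asym}

We prove Theorem \ref{thm:asym}. Fix $j$ with $H=H_j$ regular, and write
\[
v=v_j,\qquad H_c(z)=H(\gamma_cz),\qquad\vec H_c=(H_c,-cH_c').
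\]
Choose $0<\kappa\le1$ such that, for $c$ near $v$, all derivatives of $H_c$ in $(z,c)$ of order between one and four are $O(e^{-5\kappa|z|})$.

The proof uses a large parameter $A\ge4/\kappa$. Constants denoted by $C$ do not depend on $A$. The symbol $o(1)$ denotes a quantity that tends to zero, uniformly in $t\ge0$, as $\epsilon\to0$ and $L\to\infty$ with $A$ fixed.

\subsection{Modulation}

Let $\Omega(\vec a,\vec b)=\int(a_1b_2-a_2b_1)$. A computation gives
\begin{equation}\label{eq:nondeg}
\Omega(\partial_z\vec H_c,\partial_c\vec H_c)=-\frac{d}{dc}(c\gamma_cM_j)=-\gamma_c^3M_j\ne0 .
\end{equation}
By Theorem \ref{thm:orb} and the implicit function theorem, there are $C^1$ functions $\xi(t)$ and $c(t)$ such that, with $z=x-\xi(t)$,
\begin{equation}\label{eq:orth}
\vec\phi=\vec H_c(z)+\vec u,\qquad\Omega(\vec u,\partial_z\vec H_c)=\Omega(\vec u,\partial_c\vec H_c)=0 .
\end{equation}
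We write $\vec u=(u,u_2)$. Note that $\vec u$ now contains the other kinks. With $\ell=\nu(t+L)/4$ as before,
\[
|\xi-x_j|+|c-v|+\|\vec u\|_{(H^1\times L^2)(|z|\le\ell/2)}=o(1).
\]
On the whole line, $u$ is bounded in $L^\infty$, and $u_x,u_2$ are bounded in $L^2$. Put
\[
n(t)^2=\int e^{-2\kappa h(z)}u^2,\qquad\mathcal N(t)^2=\int e^{-2\kappa h(z)}(u^2+u_x^2+u_2^2).
\]

Let $Q=W'(H_c+u)-W'(H_c)$. With time derivatives taken at fixed $x$,
\begin{equation}\label{eq:sys}
\partial_tu=u_2+f_1,\qquad\partial_tu_2=u_{xx}-Q+f_2,
\end{equation}
where $(f_1,f_2)=(\dot\xi-c)\,\partial_z\vec H_c-\dot c\,\partial_c\vec H_c$. The linearized operator in the moving frame is
\[
\mathcal A\vec u=\big(u_2+cu_z,\ u_{zz}-W''(H_c)u+c\,\partial_zu_2\big).
\]
It is antisymmetric for $\Omega$. Differentiating the traveling wave equation gives $\mathcal A\partial_z\vec H_c=0$ and $\mathcal A\partial_c\vec H_c=-\partial_z\vec H_c$. So $\mathcal A\vec u$ drops out when we differentiate \eqref{eq:orth}. Using \eqref{eq:nondeg} and $|Q-W''(H_c)u|\lesssim u^2$, we find
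\begin{equation}\label{eq:mod}
|\dot c|+|\dot\xi-c|\lesssim n^2,\qquad|f_i|+|\partial_xf_i|\lesssim n^2e^{-5\kappa|z|}.
\end{equation}

\subsection{The virial estimate}

For functions of time we use two conventions.
\begin{itemize}
\item $a\preceq b$ means that $\int_0^Ta\le\int_0^Tb+C_*$ for all $T$, with $C_*$ independent of $T$. The constant $C_*$ may depend on $A$ and $\phi$.
\item $a\doteq b$ means that $a-b$ is the sum of $o(1)n^2$ and the derivative of a bounded function.
\end{itemize}
Set
\[
\zeta=e^{-h(z)/A},\qquad\beta=1-c^2,\qquad Zu=u_x+cu_2 .
\]
We have $\int\zeta^2(u^2+u_x^2+u_2^2)=o(1)$. Let $k(z)$ satisfy $|k|+|k'|\lesssim\zeta^2$, and let $g(u)$ be $u^2$ or $|u|^3$. Differentiating $\int kuu_2$ and $c\int kg(u)$, and using \eqref{eq:sys} and \eqref{eq:mod}, we obtain
\begin{align}
\int k\,(u_2^2-u_x^2-uQ)&\doteq\int k'\,u\,Zu,\label{eq:id1}\\
\int k\,g'(u)\,Zu&\doteq-\beta\int k'g(u).\label{eq:id2}
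\end{align}
By \eqref{eq:mod}, these relations may be multiplied by smooth functions of $c$.

\begin{lem}\label{lem:vir}
Let $2/A\le\lambda\le\kappa$ and $\sigma=e^{-\lambda h(z)}$. Then
\[
\int\sigma^2(Zu)^2\preceq Cn^2,\qquad\int\sigma^2(u^2+u_x^2+u_2^2)\preceq C\lambda^{-2}n^2 .
\]
\end{lem}

\begin{proof}
\emph{Step 1: the virial identity.} Let $\mathcal W=W(H_c+u)-W(H_c)-W'(H_c)u$, and put
\[
e_u=\tfrac12(u_2^2+u_x^2)+\mathcal W,\qquad p_u=-u_2u_x,\qquad q_u=\tfrac12(u_2^2+u_x^2)-\mathcal W .
\]
These are bounded in $L^1$. By \eqref{eq:sys},
\begin{align*}
\partial_te_u+\partial_xp_u&=f_2u_2+u_x\partial_xf_1+Qf_1+\big(Q-W''(H_c)u\big)\,\partial_t[H_c(z)],\\
\partial_tp_u+\partial_xq_u&=-f_2u_x-u_2\partial_xf_1-\big(Q-W''(H_c)u\big)H_c' .
\end{align*}
Let $\psi(z)=\int_0^z\zeta^2$. Since $|\psi|\le|z|$, the integrals of the right sides against $\psi$ are $O(n^2)$. Hence
\[
\frac d{dt}\int\psi\,(p_u-ce_u)=\int\zeta^2(q_u-2cp_u+c^2e_u)-\dot c\int\psi e_u+O(n^2).
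\]
By Theorem \ref{thm:orb},
\[
\int\psi e_u=\psi(+\infty)\Big(\sum_{k>j}\gamma_kM_k-\sum_{k<j}\gamma_kM_k\Big)+o(1).
\]
The main term is constant and $c$ is bounded, so $\dot c\int\psi e_u\doteq0$.

We now use the algebraic identity \eqref{eq:press}, then \eqref{eq:id1} with $k=\zeta^2$, and the bound $|\mathcal W-\frac12uQ|\lesssim|u|^3$. This gives
\[
\int\zeta^2(Zu)^2+\frac\beta2\int(\zeta^2)'u\,Zu\doteq O\Big(n^2+\int\zeta^2|u|^3\Big).
\]
Define
\begin{equation}\label{eq:V}
V=\zeta Zu+\beta\zeta'u=\zeta Zu-\beta A^{-1}h'\zeta u .
\end{equation}
By \eqref{eq:id2} with $k=(\zeta^2)'$ and $g=u^2$, the left side above is
\[
\int V^2-\frac\beta2\int(\zeta^2)'u\,Zu-\beta^2\int(\zeta')^2u^2\doteq\int V^2+\frac{\beta^2}2\int(\log\zeta)''\zeta^2u^2 .
\]
The function $(\log\zeta)''$ is bounded and supported in $|z|\le1$. Therefore
\begin{equation}\label{eq:V1}
\int V^2\preceq Cn^2+C\int\zeta^2|u|^3 .
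\end{equation}

\emph{Step 2: the cubic term.} Apply \eqref{eq:id2} with $k=\zeta^2h'$ and $g=|u|^3$, and express $Zu$ through \eqref{eq:V}. For $|z|\ge1$ we have $h''=0$ and $(h')^2=1$, while $\int_{|z|\le1}|u|^3=o(1)n^2$. We obtain
\[
\int\zeta^2|u|^3\doteq-\frac{3A}\beta\int\zeta h'\,|u|u\,V .
\]
Also,
\[
\int\zeta^2u^4\le o(1)\int\zeta^2|u|^3+CAe^{-\ell/A},
\]
and the square root of the last term is integrable in time. The Cauchy--Schwarz inequality now gives
\[
\int\zeta^2|u|^3\preceq o(1)\Big(\int V^2+n^2\Big).
\]
With \eqref{eq:V1} we conclude that $\int V^2\preceq Cn^2$.

\emph{Step 3: the weighted bounds.} Apply \eqref{eq:id2} with $k=\sigma^2h'$ and $g=u^2$. By \eqref{eq:V},
\[
\beta(\lambda-A^{-1})\int\sigma^2u^2\doteq\int\sigma^2\zeta^{-1}h'\,uV+O(n^2).
\]
Since $\sigma\le\zeta$ and $\lambda-A^{-1}\ge\lambda/2$, it follows that $\int\sigma^2u^2\preceq C\lambda^{-2}n^2$. The inequality $\sigma^2(Zu)^2\lesssim V^2+A^{-2}\sigma^2u^2$ then gives the first claim.

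Finally, $c$ stays away from $\pm1$. So for a large constant $C'$, the quadratic form $C'(Zu)^2+u_2^2-u_x^2$ in $(u_x,u_2)$ is positive definite. By \eqref{eq:id1} with $k=\sigma^2$,
\[
\int\sigma^2(u_2^2-u_x^2)\preceq C\int\sigma^2\big(u^2+(Zu)^2\big)+n^2 .
\]
This proves the second claim.
\end{proof}

\subsection{A resolvent estimate}

For $\tau\in\R$, define
\[
P_\tau=(-i\tau-v\partial_z)^2-\partial_z^2+W''(H_v),\qquad
\Lambda_\tau f=\Omega\big((f,-i\tau f-vf'),\partial_c\vec H_v\big).
\]

\begin{lem}\label{lem:res}
Given $R$ and $\tau_1$, there is a constant $C_{R,\tau_1}$ with the following property. If $|\tau|\le\tau_1$, $f\in H^1$ has compact support, and $P_\tau f=g_0+g_1'$, then
\[
\|f\|_{L^2(-R,R)}\le C_{R,\tau_1}\big(\|g_0\|_{L^1}+\|g_1\|_{L^1}+\|g_1\|_{L^2}+|\Lambda_\tau f|\big).
\]
\end{lem}

\begin{proof}
The operator $P_0:H^1\to H^{-1}$ is Fredholm, with kernel spanned by $H_v'$. By \eqref{eq:nondeg}, $\Lambda_0H_v'\ne0$. Hence
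\[
\|f\|_{H^1}\lesssim\|P_\tau f\|_{H^{-1}}+|\Lambda_\tau f|
\]
for $\tau=0$, and by perturbation for $|\tau|\le\tau_0$ with some $\tau_0>0$. Since $L^1\subset H^{-1}$, this settles small $\tau$.

Let $\tau_0\le|\tau|\le\tau_1$. Conjugation by $e^{i\tau v\gamma_v^2z}$ and the dilation $x=\gamma_vz$ turn $P_\tau$ into
\[
-\partial_x^2+W''(H)-\mu,\qquad\mu=\gamma_v^2\tau^2>0 .
\]
Let $k_\pm=(\mu-W''(\omega_\pm))^{1/2}$, taken in $[0,\infty)\cup i[0,\infty)$. The potential converges exponentially, so there are Jost solutions $f_\pm\sim e^{\pm ik_\pm x}$ as $x\to\pm\infty$. They depend continuously on $\mu$. Together with their derivatives, they are bounded on $\{\pm x\ge-\gamma_vR\}$, uniformly for $\mu$ in compact sets.

Their Wronskian does not vanish. For $\mu\le\mu_*$ this is the regularity of $H$. For $\mu>\mu_*$ we use the constants
\[
\operatorname{Im}(\overline{f_\pm}f_\pm')=\pm\operatorname{Re}k_\pm .
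\]
They are not both zero, and they do not have the same sign, so $f_+$ and $f_-$ are not proportional.

Consequently the Green function built from $f_\pm$, and its derivative in the source point, are bounded when the other point lies in a fixed interval. The bound is uniform in the source point and in $\tau$. A compactly supported $f$ is represented by this Green function, and the estimate follows.
\end{proof}

\subsection{Conclusion}

Let $\mathcal Q=\int_0^Tn^2\,dt$. We show that $\mathcal Q$ is bounded independently of $T$.

Lemma \ref{lem:vir} with $\lambda=\kappa/2$ gives $\mathcal N^2\preceq Cn^2$ and
\[
\int_{|z|\ge R}e^{-2\kappa h}u^2\preceq Ce^{-\kappa R}n^2 .
\]
We can therefore fix $R$, independent of $A$, such that
\begin{equation}\label{eq:R}
\mathcal Q\le2\int_0^T\!\!\int_{|z|\le R}u^2+C_* .
\end{equation}
We take $A\ge R$. Lemma \ref{lem:vir} with $\lambda=2/A$ gives
\begin{equation}\label{eq:2A}
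\int_{|z|\le2A}(Zu)^2\preceq Cn^2,\qquad\int_{|z|\le2A}(u^2+u_x^2+u_2^2)\preceq CA^2n^2 .
\end{equation}

We now work in the variables $(t,z)$, and we put $\mathcal T=\partial_t-v\partial_z$. By \eqref{eq:sys}, $\mathcal Tu=u_2+r_1$ and
\[
\big(\mathcal T^2-\partial_z^2+W''(H_v)\big)u=\mathcal Tr_1+\partial_zr_2+r_3,
\]
where
\[
r_1=(\dot\xi-v)u_z+f_1,\qquad r_2=(\dot\xi-v)u_2,\qquad r_3=W''(H_v)u-Q+f_2 .
\]
By \eqref{eq:mod} and \eqref{eq:2A}, $\int_{|z|\le2A}r_i^2\preceq o(1)n^2$.

Let $\chi(z)$ equal $1$ on $[-A,A]$ and be supported in $[-2A,2A]$, with $|\chi^{(k)}|\lesssim A^{-k}$. Let $\vartheta(t)$ equal $1$ on $[1,T-1]$ and be supported in $[0,T]$, with bounded derivatives. Put $\tilde u=\vartheta\chi u$. We have
\[
[\mathcal T^2-\partial_z^2,\chi]u=-2\chi'\big(Zu+(v-c)u_2+vr_1\big)-(1-v^2)\chi''u .
\]
Terms containing derivatives of $\vartheta$ are bounded in $L^2_{t,z}$, uniformly in $T$. So \eqref{eq:2A} gives
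\[
\big(\mathcal T^2-\partial_z^2+W''(H_v)\big)\tilde u=g_0+\mathcal Tg_1+\partial_zg_2,
\]
where the $g_i$ are supported in $|z|\le2A$ and
\begin{equation}\label{eq:g}
A\sum_i\|g_i\|_{L^2_{t,z}}^2\le\big(CA^{-1}+o(1)\big)\mathcal Q+C_* .
\end{equation}

In the second orthogonality condition in \eqref{eq:orth}, replace $c$ by $v$ and $\vec u$ by $(\chi u,\mathcal T(\chi u))$. The error is at most $(Ce^{-\kappa A}+o(1))\mathcal N$. Therefore
\begin{equation}\label{eq:Lam}
\big\|\Omega\big((\tilde u,\mathcal T\tilde u),\partial_c\vec H_v\big)\big\|_{L^2_t}^2\le\big(CA^{-1}+o(1)\big)\mathcal Q+C_* .
\end{equation}

Take the Fourier transform in $t$, so that $\partial_t$ becomes $-i\tau$. For $|\tau|\le\tau_1$ we apply Lemma \ref{lem:res}, together with \eqref{eq:g}, \eqref{eq:Lam} and the inequality $\|g\|_{L^1}\lesssim A^{1/2}\|g\|_{L^2}$ for $g$ supported in $|z|\le2A$. For $|\tau|>\tau_1$ we use
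\[
\int_{\R}\int_{|z|\le R}|\partial_t\tilde u|^2\le C\int_0^T\mathcal N^2+C_*\le C\mathcal Q+C_* .
\]
By Plancherel's theorem and \eqref{eq:R},
\[
\mathcal Q\le\Big(C\tau_1^{-2}+C_{R,\tau_1}'\big(A^{-1}+o(1)\big)\Big)\mathcal Q+C_* .
\]
Choose $\tau_1$ large, then $A$ large, and then $\epsilon_0$ small and $L_0$ large. The coefficient of $\mathcal Q$ on the right is then at most $\frac12$. Hence
\[
\int_0^\infty\mathcal N(t)^2\,dt<\infty .
\]

By \eqref{eq:sys}, $|\frac d{dt}\mathcal N^2|\lesssim\mathcal N^2$. So $\mathcal N(t)\to0$. By \eqref{eq:mod}, $\dot c$ is integrable and $\dot\xi-c\to0$. Thus $c(t)$ and $\dot\xi(t)$ converge to a common limit $v_j^+$. Since $\xi-x_j$ is bounded, Theorem \ref{thm:orb} gives $|v_j^+-v_j|\le C(\epsilon+e^{-\theta L})$. Theorem \ref{thm:asym} follows, with $\xi_j=\xi$. \qed

\begin{thebibliography}{99}

\bibitem{AMP} M.~A. Alejo, C. Mu\~noz and J.~M. Palacios, On asymptotic stability of the sine-Gordon kink in the energy space, Comm. Math. Phys. 402 (2023).

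\bibitem{GC} G. Chen, Strichartz estimates for wave equations with charge transfer Hamiltonians, Mem. Amer. Math. Soc. 273 (2021); arXiv:1610.05226.

\bibitem{GC4} G. Chen, Multisolitons for the defocusing energy critical wave equation with potentials, Comm. Math. Phys. 364 (2018); arXiv:1705.03120.

\bibitem{CJ1} G. Chen and J. Jendrej, Kink networks for scalar fields in dimension $1+1$, Nonlinear Anal. 215 (2022).

\bibitem{CJ2} G. Chen and J. Jendrej, Asymptotic stability and classification of multi-solitons for Klein--Gordon equations, Comm. Math. Phys. 405 (2024).

\bibitem{CLL} G. Chen, J. Liu and B. Lu, Long-time asymptotics and stability for the sine-Gordon equation, arXiv:2009.04260.

\bibitem{CM} G. Chen and A. Moutinho, Dispersive analysis for one-dimensional charge transfer models, arXiv:2505.00867.

\bibitem{CuM} S. Cuccagna and M. Maeda, The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$, J. Funct. Anal. 288 (2025).

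\bibitem{De} J. Derezi\'nski, Asymptotic completeness of long-range $N$-body quantum systems, Ann. of Math. 138 (1993).

\bibitem{Gr} G.~M. Graf, Asymptotic completeness for $N$-body short-range quantum systems: a new proof, Comm. Math. Phys. 132 (1990).

\bibitem{HPW} D.~B. Henry, J.~F. Perez and W.~F. Wreszinski, Stability theory for solitary-wave solutions of scalar field equations, Comm. Math. Phys. 85 (1982).

\bibitem{JKL} J. Jendrej, M. Kowalczyk and A. Lawrie, Dynamics of strongly interacting kink-antikink pairs for scalar fields on a line, Duke Math. J. 171 (2022).

\bibitem{KK} E. Kopylova and A. Komech, On asymptotic stability of moving kink for relativistic Ginzburg--Landau equation, Comm. Math. Phys. 302 (2011).

\bibitem{KMM1} M. Kowalczyk, Y. Martel and C. Mu\~noz, Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space, J. Amer. Math. Soc. 30 (2017).

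\bibitem{KMM2} M. Kowalczyk, Y. Martel and C. Mu\~noz, Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes, J. Eur. Math. Soc. 24 (2022).

\bibitem{KMMV} M. Kowalczyk, Y. Martel, C. Mu\~noz and H. Van Den Bosch, A sufficient condition for asymptotic stability of kinks in general $(1+1)$-scalar field models, Ann. PDE 7 (2021).

\bibitem{MMT1} Y. Martel, F. Merle and T.-P. Tsai, Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations, Comm. Math. Phys. 231 (2002).

\bibitem{MMT2} Y. Martel, F. Merle and T.-P. Tsai, Stability in $H^1$ of the sum of $K$ solitary waves for some nonlinear Schr\"odinger equations, Duke Math. J. 133 (2006).

\bibitem{Mou} A. Moutinho, Dynamics of two interacting kinks for the $\phi^6$ model, Comm. Math. Phys. 401 (2023).

\bibitem{MP} C. Mu\~noz and J.~M. Palacios, Nonlinear stability of 2-solitons of the sine-Gordon equation in the energy space, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 36 (2019).

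\bibitem{Per} G. Perelman, Asymptotic stability of multi-soliton solutions for nonlinear Schr\"odinger equations, Comm. Partial Differential Equations 29 (2004).

\bibitem{RSS} I. Rodnianski, W. Schlag and A. Soffer, Dispersive analysis of charge transfer models, Comm. Pure Appl. Math. 58 (2005).

\bibitem{RSS2} I. Rodnianski, W. Schlag and A. Soffer, Asymptotic stability of $N$-soliton states of NLS, arXiv:math/0309114.

\end{thebibliography}

\end{document}
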